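\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmks*}{Remarks}
\newtheorem*{rmk*}{Remark}
\newtheorem*{prob*}{Problem}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The optimal decay rates for the stability of quasiperiodic localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine how slowly a perturbation $W$ of a smooth one-frequency Schr\"odinger
operator with Diophantine frequency may decay without destroying localization in the
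region of positive Lyapunov exponent. For every phase and almost every value of a local
coupling, exponential localization survives if $W(n)=o(1/\log\log|n|)$, and pure point
spectrum survives if $W(n)=o(1/\log\log^*|n|)$, where $\log^*$ is the iterated logarithm.

Both statements become false when $o$ is replaced by $O$, and a single perturbation
serves as a counterexample for almost every phase. In particular, a perturbation tending
to zero can make the essential spectrum of the supercritical almost Mathieu operator
purely singular continuous for almost every phase.
\end{abstract}

\section{Introduction}

Our subject is the behaviour of the operators
\[ [H_\theta\psi](n)=\psi(n+1)+\psi(n-1)+v(\theta+n\alpha)\psi(n)~,\quad \psi\in\ell^2(\Z)~, \]
under the addition of a real potential $W$ which tends to zero at infinity. Here
$\theta\in\T=\R/\Z$, the function $v\in C^\infty(\T,\R)$ is not constant, and $\alpha$ is
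Diophantine: for some $c>0$ and some integer $\tau\geq2$,
\begin{equation}\label{eq:dc}
\operatorname{dist}(k\alpha,\Z)\geq c|k|^{-\tau}\quad(k\neq0)~.
\end{equation}
The example to keep in mind is the almost Mathieu operator,
$v(x)=2\lambda\cos2\pi x$, with $\lambda>1$.

Let $\Sigma$ be the spectrum of $H_\theta$, let $N$ be the density of states measure, and let
$L(E)=\int\log|E-x|\,dN(x)$ be the Lyapunov exponent (see \cite[Chapter~9]{CFKS}). Put
\[ \Sigma_\gamma=\{E\in\Sigma\,\mid\,L(E)>\gamma\}\quad(\gamma\geq0)~. \]
When $v$ is analytic, $H_\theta$ is localized on $\Sigma_0$ for almost every $\theta$: its
spectrum there is pure point, and the eigenfunctions decay exponentially. This is due to
Jitomirskaya \cite{J} for the almost Mathieu operator and to Ge and Jitomirskaya \cite{GJ}
in general; Bourgain and Goldstein \cite{BG} proved it earlier for typical frequencies.

\begin{prob*}
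How fast must $W$ decay in order that localization persist? Is it enough that $W(n)\to0$?
\end{prob*}

For the Anderson model with a regular single-site distribution, no decay is needed
\cite{DeSS}. For a fixed operator, on the other hand, dense point spectrum can be destroyed
by a perturbation of rank one \cite{G,DMS}, so the problem has to be posed for typical values of
some parameter. Del Rio, Simon and Stolz \cite{DSS} took this parameter to be a boundary
condition, and treated compactly supported $W$. Kiselev, Last and Simon \cite{KLS} extended
their theory to short-range $W$, and Breuer and Last \cite{BL} to decaying random $W$. The
quasiperiodic problem was taken up by Damanik, Li, You and Zhou \cite{DLYZ}, who showed that
the localization theorem of \cite{BG} survives exponentially decaying perturbations.

We follow the setting of \cite{DSS,KLS}. On the whole line, the part of the boundary condition
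is played by the coupling $s\in\R$ in
\[ H^W_{\theta,s}=H_\theta+W+s\Pi~, \]
where $\Pi$ is the orthogonal projection onto the span of $\delta_0$ and $\delta_1$.

\vspace{2mm}
The answer can be guessed as follows. A perturbation of size $\epsilon$ can bring into
resonance about one site in $1/\epsilon$. These sites form a band of width
$e^{-C/\epsilon}$. Thus on one length scale a fraction $e^{-C/\epsilon}$ of the energies can be
made conducting, and a typical energy is affected infinitely often only if the size of the
perturbation on the $k$-th scale is at least of order $1/\log k$. To spoil exponential decay, it
is enough to use geometrically growing scales, so that $k\approx\log n$. To spoil square
summability, each scale has to be exponentially longer than the previous one. Then
$k\approx\log^*n$, where $\log^*n$ is the number of times one has to take the logarithm of $n$ to
get a number $\leq1$.

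\begin{thm}\label{thm:stable}
Let $\theta\in\T$.
\begin{enumerate}
\item[(a)] If $W(n)=o(1/\log\log|n|)$, then for almost every $s$ the operator $H^W_{\theta,s}$
is pure point on $\Sigma_0$, and every eigenfunction with eigenvalue $E\in\Sigma_0$ decays
exponentially at the rate $L(E)$.
\item[(b)] If $W(n)=o(1/\log\log^*|n|)$, then for almost every $s$ the operator
$H^W_{\theta,s}$ is pure point on $\Sigma_0$.
\end{enumerate}
\end{thm}

\noindent Our main result is that neither rate can be improved, even if one is allowed to discard
a null set of phases.

\begin{thm}\label{thm:sharp}
For every $\gamma>0$ there are potentials $W_1,W_2$ of arbitrarily small supremum norm, with
\[ W_1(n)=O\Big(\frac1{\log\log|n|}\Big)~,\qquad W_2(n)=O\Big(\frac1{\log\log^*|n|}\Big)~, \]
such that the following holds for almost every $(\theta,s)$.
\begin{enumerate}
\item[(a)] $H^{W_1}_{\theta,s}$ is pure point on $\Sigma_\gamma$, but no eigenfunction with
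eigenvalue in $\Sigma_\gamma$ decays exponentially.
\item[(b)] $H^{W_2}_{\theta,s}$ is purely singular continuous on $\Sigma_\gamma$.
\item[(c)] For both operators, the spectral projection of $I\cap\Sigma_\gamma$ is non-zero
whenever $I$ is an interval with $|I\cap\Sigma_\gamma|>0$.
\end{enumerate}
\end{thm}

\begin{rmks*}\hfill
\begin{enumerate}
\item Part (c) shows that (a) and (b) are not vacuous: the spectral mass does not escape to the
eigenvalues which $W$ creates in the gaps of $\Sigma$.
\item By the Fubini theorem, $s$ can be fixed in Theorem~\ref{thm:sharp} and absorbed into $W$.
So the second question of the Problem has a negative answer also without any averaging over $s$.
\item In Theorem~\ref{thm:stable} some averaging is necessary, since for even $v$ the operator
$H_\theta$ has no eigenvalues for generic $\theta$ \cite{JS}. We do not prove that one can take
$s=0$ and average over $\theta$ instead, or over $\alpha$ as in \cite{DLYZ}.
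\end{enumerate}
\end{rmks*}

Constants $C,c>0$ may depend on $v,\alpha,\gamma$, and are not the same at each occurrence.
Lebesgue measure is denoted by $|\cdot|$.

\vspace{2mm}
Section~\ref{s:prel} contains the tools. The one behind Theorem~\ref{thm:stable} is an estimate
of the set of energies at which a determinant is much smaller than the Lyapunov exponent
predicts. In Section~\ref{s:metal} we construct a perturbation of size $O(1/Q)$ for which all
solutions are bounded on a set of phases and energies of measure $e^{-CQ}$. This is the core of
the paper. It is a quantitative and smooth counterpart of the theorem of Avila, Bochi and
Damanik \cite{ABD} that a cocycle which is not uniformly hyperbolic can be approximated by cocycles
conjugate to rotations. The theorems are proved in Section~\ref{s:proofs}, and
Section~\ref{s:amo} spells them out for the almost Mathieu operator.

\section{Preliminaries}\label{s:prel}

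\subsection{Transfer matrices and angles}

For $a,b\in\R$ set
\[ S(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix}~,\qquad U(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}~, \]
and let $R_\rho$ be the rotation by the angle $\rho$. For a word $\ba=(a_1,\dots,a_n)\in\R^n$ we write
$S(\ba)=S(a_n)\cdots S(a_1)$. If $\psi$ solves the Schr\"odinger equation with potential $V$ and
energy $E$, then $\Psi(n)=(\psi(n+1),\psi(n))^T$ satisfies $\Psi(n)=S(E-V(n))\Psi(n-1)$.

Let $u(\vartheta)=(\cos\vartheta,\sin\vartheta)^T$. Define $F_a(\vartheta)\in\R$, continuously in
$(a,\vartheta)$, by the conditions that $S(a)u(\vartheta)$ is a positive multiple of
$u(F_a(\vartheta))$ and $F_0(\vartheta)=\vartheta+\pi/2$. Put
$F_\ba=F_{a_n}\circ\dots\circ F_{a_1}$. This is an increasing diffeomorphism of $\R$ which commutes
with the translation by $\pi$. With $y_i=S(a_i)\cdots S(a_1)u(\vartheta)$, one computes
\[ \partial_\vartheta F_\ba(\vartheta)=\frac1{|y_n|^2}~,\qquad
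   \partial_{a_i}F_\ba(\vartheta)=-\frac{\langle y_{i-1},e_1\rangle^2}{|y_n|^2}~. \]
Thus $F_\ba$ is non-increasing in each letter. Moreover,
$\langle y_0,e_1\rangle^2+\langle y_1,e_1\rangle^2=|y_1|^2$. Hence, if $n\geq2$, the letters are
bounded by a constant, and $\one=(1,\dots,1)$, then
\begin{equation}\label{eq:twist}
\partial_\sigma F_{\ba+\sigma\one}(\vartheta)\big|_{\sigma=0}\leq-e^{-Cn}~.
\end{equation}

\subsection{Periodic approximation}\label{s:per}

Let $q_m$ be the denominators of the convergents of $\alpha$. By (\ref{eq:dc}),
$q_{m+1}\leq Cq_m^\tau$. Let $p/Q$ be a convergent, with $Q$ large, and set
\[ V^j(i)=v\Big(\frac{j+ip}Q\Big)\quad(j\in\Z/Q\Z)~. \]
These $Q$-periodic potentials are translates of one another. Since $|\alpha-p/Q|<Q^{-2}$,
\begin{equation}\label{eq:close}
|v(x+i\alpha)-V^j(i)|\leq\frac CQ\Big(1+\frac{|i|}Q\Big)\quad\text{if}\quad
\Big|x-\frac jQ\Big|\leq\frac1Q~.
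\end{equation}
Let $\Delta_Q(E)$ be their common discriminant, that is, the trace of the transfer matrix over a
period. It is a monic polynomial of degree $Q$, and we denote by $\omega_Q$ the normalized counting
measure of its zeros. The L\'evy distance $d(\nu,\nu')$ between two probability measures is the infimum
of the $\epsilon>0$ such that, for all $E$,
\[ \nu(-\infty,E-\epsilon]-\epsilon\leq\nu'(-\infty,E]\leq\nu(-\infty,E+\epsilon]+\epsilon~. \]

\begin{lemma}\label{lem:per}\hfill
\begin{enumerate}
\item[(i)] For every $E\in\Sigma$, some band of $V^0$ is contained in $[E-C/Q,E+C/Q]$.
\item[(ii)] For every $E\in\Sigma$ and $\theta\in\T$, every interval of $4Q$ sites supports a
unit vector $f$ with $\|(H_\theta-E)f\|\leq C/Q$.
\item[(iii)] $d(\omega_Q,N)\leq C/Q$. The normalized eigenvalue counting measure $\nu$ of the
restriction of $H_\theta$ to any interval of $n$ sites satisfies $d(\nu,N)\leq Cn^{-c}$.
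\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of Avron, van Mouche and Simon \cite{AMS}, the union of the spectra over all phases is
$\frac12$-H\"older continuous in the frequency, in the Hausdorff metric. So $E$ is within $C/Q$ of
the spectrum of the potential $v(x+ip/Q)$ for some $x$, and this potential is within $C/Q$ of
some $V^j$. The band functions are $2$-Lipschitz in the quasimomentum, so the bands have length at
most $2\pi/Q$. This proves (i).

For (ii), choose $j$ by (\ref{eq:close}), take a Bloch solution for $V^j$ with energy within $C/Q$
of $E$, and multiply it by a tent function supported on the interval. The modulus of the Bloch
solution is $Q$-periodic, so the cutoff produces a relative error $O(1/Q)$.

For (iii), cut the interval into blocks of length $Q$. Up to an operator of norm $C/Q$ and an
operator of rank two, each block is a Floquet matrix whose characteristic polynomial is $\Delta_Q$.
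By the min-max principle, $d(\nu,\omega_Q)\leq C/Q+CQ/n$. Let $n\to\infty$ to get the first claim.
For the second one, take the largest denominator $Q\leq\sqrt n$.
\end{proof}

\subsection{An estimate on logarithmic potentials}

The next statement is of Cartan--Remez type. For analytic $v$, related bounds were obtained by
Goldstein and Schlag \cite{GS} for Dirichlet determinants, and by Shamis \cite{Sh} for the
discriminants of periodic approximants as functions of the phase. The point here is that only
the L\'evy distance enters.

\begin{prop}\label{prop:pot}
Let $\nu_k$ be probability measures on a fixed bounded interval, and suppose that
$d(\nu_k,N)\log k\to0$. Then
\[ \int\log|E-x|\,d\nu_k(x)\to L(E)\quad\text{for almost every }E\in\R~. \]
\end{prop}

\begin{proof}
Choose $\epsilon_k>d(\nu_k,N)$ with $\epsilon_k\log k\to0$. For $M\geq1$ let $X_M$ be the set of
$E\in[-M,M]$ such that $N[E-t,E+t]\leq Mt$ for all $t>0$. By the maximal inequality, almost every
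$E$ belongs to some $X_M$. For $E\in X_M$,
\begin{equation}\label{eq:mass}
\nu_k[E-t,E+t]\leq CMt\quad(t\geq\epsilon_k)~.
\end{equation}
Fix $t_0>0$. For large $k$, the integral in the statement equals
\[ \int\log\max(|E-x|,t_0)\,d\nu_k(x)-\int_{\epsilon_k}^{t_0}\nu_k[E-t,E+t]\,\frac{dt}t-g_k(E)~, \]
where $g_k(E)=\int\log_+(\epsilon_k/|E-x|)\,d\nu_k(x)$. The first term converges to a number within
$Mt_0$ of $L(E)$, and the second one is at most $CMt_0$. As $t_0$ is arbitrary, it remains to show
that $g_k\to0$ almost everywhere on $X_M$.

Cover $X_M$ by at most $CM/\epsilon_k$ intervals $I$ of length $\epsilon_k$, each of which meets
$X_M$. For $E\in I$, only the tripled interval $3I$ contributes to $g_k(E)$. By (\ref{eq:mass}),
$\nu_k(3I)\leq\mu:=CM\epsilon_k$. If $\nu_k(3I)\neq0$, Jensen's inequality gives
\[ \int_Ie^{g_k/(2\mu)}dE\leq\frac1{\nu_k(3I)}\int_{3I}\int_I
   \max\Big(1,\frac{\epsilon_k}{|E-x|}\Big)^{1/2}dE\,d\nu_k(x)\leq C\epsilon_k~. \]
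Therefore, for every $\eta>0$,
\[ \big|\{E\in X_M\,\mid\,g_k(E)>\eta\}\big|\leq CM\exp\Big[-\frac\eta{CM\epsilon_k}\Big]~. \]
This is summable in $k$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Spectral averaging}

Let $H$ be bounded and self-adjoint, let $\chi$ be an orthogonal projection of finite rank, and let
$f$ be a unit vector in its range. The spectral averaging formula (see \cite{Si}) states that,
for Borel sets $X$,
\begin{equation}\label{eq:avg}
\int_\R\langle f,1_X(H+s\chi)f\rangle\,ds=|X|~.
\end{equation}
The pair $\delta_0,\delta_1$ is cyclic for every Schr\"odinger operator on $\Z$. Hence, as in the
work of Simon and Wolff \cite{SW},
\begin{equation}\label{eq:null}
|X|=0\quad\Longrightarrow\quad1_X(H^W_{\theta,s})=0\ \text{ for almost every }s~.
\end{equation}

\subsection{Cocycles close to a rotation}

Let $A:\T\to SL_2(\R)$ be continuous and close to $R_{\rho_0}$. Its action on angles has a lift
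close to $\vartheta\mapsto\vartheta+\rho_0$, and we denote by $\rho(A)$ the fibered rotation number of
this lift over $y\mapsto y+\alpha$ (see \cite{H}). It is continuous in $A$, monotone in the lift, and
invariant under conjugation by maps close to the identity. Also,
$|\rho(A)-\rho_0|\leq C\|A-R_{\rho_0}\|_{C^0}$. Fix $c_0>0$ so small that the compact set
\[ \mathcal D=\big\{\rho\in[0,\pi]\,\mid\,|e^{2i\rho}-e^{2\pi ik\alpha}|\geq c_0(1+|k|)^{-\tau}
   \text{ for all }k\in\Z\big\} \]
has positive measure. We need a smooth version of the theorem of Dinaburg and Sinai \cite{DS}
(cf.\ \cite{H}), and recall its proof.

\begin{lemma}\label{lem:kam}
There are $r$ and $\epsilon_0>0$ with the following property. If $A$ is smooth,
$\|A-R_{\rho_0}\|_{C^r}\leq\epsilon_0$, and $\rho=\rho(A)\in\mathcal D$, then
$B(y+\alpha)^{-1}A(y)B(y)=R_\rho$ for a continuous $B:\T\to SL_2(\R)$ with $\|B-I\|\leq1/2$.
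\end{lemma}

\begin{proof}
Let $a=4\tau+6$, $b=2\tau+4$, $r=8\tau+15$. Write $A=R_\rho e^Z$, and suppose that
\begin{equation}\label{eq:kam}
\|Z\|_{C^0}\leq M^{-a}~,\qquad\|Z\|_{C^r}\leq M^b
\end{equation}
for a large $M$. Initially this holds if $\epsilon_0$ is small. Let $Z_M$ be the sum of the Fourier
modes of $Z$ of order at most $M$, and let $Z^0$ be the $so_2$ component of the mean of $Z$. By
(\ref{eq:dc}) and the definition of $\mathcal D$, the equation
\[ R_\rho^{-1}Y(y+\alpha)R_\rho-Y(y)=Z_M(y)-Z^0 \]
has a solution with $\|Y\|_{C^j}\leq CM^{\tau+1}\|Z\|_{C^j}$ for $j=0,r$. Then
$e^{-Y(y+\alpha)}A(y)e^{Y(y)}=R_\rho e^{Z'(y)}$, where
\[ \|Z'-Z^0\|_{C^0}\leq C(M^{2\tau+2-2a}+M^{b+1-r})~,\qquad\|Z'\|_{C^r}\leq CM^{\tau+1+b}~. \]
The new cocycle still has rotation number $\rho$, so $\|Z^0\|\leq C\|Z'-Z^0\|_{C^0}$. It follows that
$Z'$ satisfies (\ref{eq:kam}) with $M^{3/2}$ in place of $M$. On iterating, the product of the maps
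$e^Y$ converges uniformly to the required $B$.
\end{proof}

\section{Small perturbations with bounded solutions}\label{s:metal}

\begin{prop}\label{prop:metal}
Let $\gamma>0$, let $Q$ be a sufficiently large denominator, and let $E_0\in\Sigma$ satisfy
$|\Delta_Q(E_0)|\geq2e^{\gamma Q}$. Then there are an integer $n\leq CQ$, smooth functions
$w_1,\dots,w_n:\T\to[-C/Q,C/Q]$, and a compact set
\[ G\subset\T\times[E_0-1/Q,E_0+1/Q]~,\qquad|G|\geq e^{-CQ}~, \]
with the following property. For $(\varphi,E)\in G$ and $x\in\T$, consider the potential
\[ V(ln+i)=v\big(x+\varphi+(ln+i)\alpha\big)+w_i(x+ln\alpha)\quad(l\in\Z,\ 1\leq i\leq n)~. \]
Its transfer matrix at energy $E$ between any two sites has norm at most $e^{CQ}$.
\end{prop}

Throughout this section $Q$ and $E_0$ are as in the proposition, and all bounds are uniform in
them. We call a smooth function \emph{tame} if, for each $r$, its $C^r$ norm is at most $e^{C_rQ}$.
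Tameness is preserved under composition, under division by a function of modulus at least
$e^{-CQ}$, and under taking the product of $O(Q)$ tame matrices with bounded entries. It is also
preserved by the implicit function theorem, if the relevant partial derivative has modulus at least
$e^{-CQ}$.

Let $\bz^j$ be the periodic sequence with letters $E_0-V^j(i)$, $i\geq1$. We say that a word is
\emph{near} $\bz^j$ if each of its letters is within $C/Q$ of the corresponding letter of $\bz^j$.
The lengths of our words will be multiples of $Q$, so a concatenation of words near $\bz^j$ is
near $\bz^j$. A word near $\bz^{j+1}$ is also near $\bz^j$.

The first step uses a band near $E_0$ to turn a given direction into another one.

\begin{lemma}\label{lem:steer}
There is an integer $\kappa$ such that, for each $j$ and $|\vartheta-\vartheta'|\leq2\pi$, there is a
word $\ba=\ba^j(\vartheta,\vartheta')$ of length $10Q$, near $\bz^j$ and tame in
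$(\vartheta,\vartheta')$, with $F_\ba(\vartheta)=\vartheta'+\pi\kappa$.
\end{lemma}

\begin{proof}
Let $[E_-,E_+]$ be the band given by Lemma~\ref{lem:per}(i). Let $t(E)$ be the translation number of
the map $F$ which corresponds to one period of $V^j$ at energy $E$. It does not depend on $j$, since
these maps are conjugate. It is continuous and non-increasing, and $\Delta_Q=2\cos t$ on the band.
Hence $t(E_+)=\pi l$ and $t(E_-)=\pi(l+1)$ for an integer $l$.

Let $\ba(E)$ be the word which corresponds to ten periods of $V^j$ at energy $E$. Then
$|F_{\ba(E)}(\vartheta)-\vartheta-10t(E)|<\pi$. Consequently, as $E$ runs over the band,
$F_{\ba(E)}(\vartheta)-\vartheta$ takes all values in $[\pi(10l+1),\pi(10l+9)]$. Take
$\kappa=10l+5$. By (\ref{eq:twist}), the solution $E\in[E_-,E_+]$ of
$F_{\ba(E)}(\vartheta)=\vartheta'+\pi\kappa$ is unique and tame.
\end{proof}

The second step uses the size of the discriminant to control the length of a vector as well.

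\begin{lemma}\label{lem:stretch}
There are integers $\kappa'$ and $\ell\leq CQ$, with $Q\mid\ell$, and for each $j$ a tame curve
$\bg^j:[-Q,Q]\to\R^\ell$ of words near $\bz^j$, such that
\[ F_{\bg^j(t)}(0)=\pi\kappa'~,\qquad|S(\bg^j(t))e_1|=e^t~. \]
\end{lemma}

\begin{proof}
The transfer matrix $M$ over one period of $\bz^j$ is hyperbolic, with spectral radius
$\Lambda\geq e^{\gamma Q}$. Let $e_u,e_s$ be unit eigenvectors, expanded and contracted respectively.
The corresponding map $F$ has translation number $\pi l_0$, where the integer $l_0$ does not depend
on $j$. Let $K$ be a large integer, to be chosen below, and set $\zeta=\Lambda^{-K}$. For
$|t|\leq K\gamma Q/2$ we have $\zeta e^{|t|}\leq e^{-K\gamma Q/2}$, and
\[ M^K(e_s+\zeta e^te_u)=\pm e^t(e_u+\zeta e^{-t}e_s)~. \]
For $0\leq\xi\leq1/2$, let $\vartheta_1(\xi)$ and $\vartheta_2(\xi)$ be continuous determinations
of the angles of the lines spanned by $e_s+\xi e_u$ and $e_u+\xi e_s$. Each varies by at most
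$\pi/6$. We choose them so that $|\vartheta_1(0)|\leq\pi/2$ and
\[ F^K(\vartheta_1(\zeta e^t))=\vartheta_2(\zeta e^{-t})+\pi Kl_0~. \]
The map $F^K-\pi Kl_0$ moves each point by less than $\pi$, so $|\vartheta_1|,|\vartheta_2|\leq2\pi$.

Consider the word which consists of $\ba^j(0,\vartheta_1(\zeta e^t))$, then $K$ periods of $\bz^j$,
and then $\ba^j(\vartheta_2(\zeta e^{-t}),0)$. It has length $\ell=(K+20)Q$, and it takes the angle
$0$ to $\pi\kappa'$, where $\kappa'=2\kappa+Kl_0$. It multiplies the length of $e_1$ by $e^{m(t)}$,
where
\[ m(t)=t+f_1(\zeta e^t)+f_2(\zeta e^{-t})~. \]
Here $f_1(\xi)$ is the logarithm of the stretching by the first piece minus $\log|e_s+\xi e_u|$, and
$f_2(\xi)$ is the logarithm of the stretching by the last piece plus $\log|e_u+\xi e_s|$. By
Lemma~\ref{lem:steer}, $|f_i|\leq C_1Q$ and $|f_i'|\leq e^{C_1Q}$ on $[0,1/2]$, with $C_1$ independent of $K$.

Now choose $K$ so that $K\gamma/2\geq2C_1+1$. Then $1/2\leq m'\leq3/2$, and the range of $m$ contains
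$[-Q,Q]$. Taking $m$ as the parameter, we obtain $\bg^j$.
\end{proof}

The third step joins the words for different $j$ into a closed curve.

\begin{lemma}\label{lem:loop}
There are $n\leq CQ$ and tame functions $w_1,\dots,w_n:\T\to[-C/Q,C/Q]$ such that the word
\begin{equation}\label{eq:word}
\ba(x)=\big(E_0-v(x+i\alpha)-w_i(x)\big)_{1\leq i\leq n}
\end{equation}
satisfies $S(\ba(x))e_1=e_1$ for all $x\in\T$.
\end{lemma}

\begin{proof}
Fix $j$, and let $\delta\leq C/Q$ be the largest difference between corresponding letters of
$\bg^j(0)$ and $\bg^{j+1}(0)$. For $0\leq\xi\leq1$ put
\[ \bc(\xi)=(1-\xi)\bg^j(0)+\xi\bg^{j+1}(0)+\sigma(\xi)\one~, \]
where $\sigma(\xi)$ is determined by $F_{\bc(\xi)}(0)=\pi\kappa'$. Letter by letter, the choice
$\sigma=\delta$ gives a word which is at least $\bg^j(0)$, and $\sigma=-\delta$ gives one which is at
most $\bg^j(0)$. By monotonicity and (\ref{eq:twist}), $\sigma(\xi)\in[-\delta,\delta]$ exists, is
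unique and tame, and vanishes at $\xi=0,1$. We have
\[ S(\bc(\xi))e_1=(-1)^{\kappa'}e^{m(\xi)}e_1~,\qquad m(0)=m(1)=0~,\qquad|m|\leq C_2Q~. \]

Fix an even integer $J\geq C_2+1$, and put $n=J\ell$ and $t(\xi)=-m(\xi)/(J-1)\in[-Q,Q]$. For
$1\leq i\leq J$, concatenate $i-1$ copies of $\bg^{j+1}(t(\xi))$, the word $\bc(\xi)$, and $J-i$ copies
of $\bg^j(t(\xi))$. The resulting word is near $\bz^j$, and its matrix fixes $e_1$. As $\xi$ goes from
$0$ to $1$, the $i$-th piece changes from $\bg^j(0)$ to $\bg^{j+1}(0)$, while the other pieces return to
their initial values. Taken in succession, these $J$ paths lead from $J$ copies of $\bg^j(0)$ to $J$
copies of $\bg^{j+1}(0)$.

Traverse them while $x$ runs through $[j/Q,(j+1)/Q]$, reparametrizing each path by a fixed smooth
function which is constant near the endpoints. Doing this for all $j\in\Z/Q\Z$, we get a tame map
$\ba:\T\to\R^n$. Define $w_i$ by (\ref{eq:word}). Then $|w_i|\leq C/Q$ by (\ref{eq:close}).
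\end{proof}

The last step is an exponentially small correction which makes the cocycle elliptic. Fix once and for
all a Lebesgue density point $\rho_0$ of $\mathcal D$.

\begin{lemma}\label{lem:ell}
One can choose tame functions $w_i:\T\to[-C/Q,C/Q]$ and a tame map $B:\T\to SL_2(\R)$ so that the word
(\ref{eq:word}) satisfies
\[ B(y+\alpha)^{-1}S(\ba(ny))B(y)=R_{\rho_0}\quad(y\in\T)~. \]
\end{lemma}

\begin{proof}
Start with the word from Lemma~\ref{lem:loop}. Then $S(\ba(x))=U(b(x))$ with $b$ tame. Let
$b_0$ be the mean of $b$. By (\ref{eq:dc}), the equation $h(x+n\alpha)-h(x)=b(x)-b_0$ has a tame
solution, and
\[ S(\ba(x))=U(h(x+n\alpha))\,U(b_0)\,U(-h(x))~. \]

Let $\eta=e^{-C_3Q}$, with $C_3$ to be chosen. Take $b'=b_0\pm\eta$ with $|b'|\geq\eta$. The points
$k\alpha$, $0\leq k<q_m$, are $2/q_m$-dense in $\T$. So there are an integer $|k|\leq C\eta^{-\tau}$ and an
angle $\rho_1\equiv\rho_0+2\pi k\alpha\pmod{2\pi}$ with $\eta\leq|\rho_1|\leq2\eta$ and $\rho_1b'<0$. Put
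\[ P=\begin{pmatrix}1&b'\\-c'&1-b'c'\end{pmatrix}~,\qquad c'=\frac{2-2\cos\rho_1}{b'}~. \]
This matrix has determinant $1$ and trace $2\cos\rho_1$, and $\|P-U(b_0)\|\leq C\eta$. Its upper right
entry has the same sign as that of $R_{\rho_1}$. Hence $\Gamma^{-1}P\Gamma=R_{\rho_1}$ for some
$\Gamma\in SL_2(\R)$ with $\|\Gamma\|\leq e^{CQ}/\eta$. Define $Z$ by
\[ U(h(x+n\alpha))\,P\,U(-h(x))=S(\ba(x))e^{Z(x)}~. \]
Then $Z$ is tame, and $\|Z\|_{C^0}\leq e^{CQ}\eta$ with $C$ independent of $C_3$. Choose $C_3$ so that
$\|Z\|_{C^0}\leq e^{-Q}$. It is enough to change the letters, tamely and by at most $Ce^{-Q}$, so that
$S(\ba)$ becomes $S(\ba)e^Z$. Indeed, we can then take $B(y)=U(h(ny))\,\Gamma R_{2\pi ky}$.

For this we use three consecutive sites at a time, as in \cite{ABD}. Since
\[ S(a_3)S(a_2)S(a_1)=\begin{pmatrix}*&1-a_2a_3\\a_1a_2-1&-a_2\end{pmatrix}~, \]
the map $(a_1,a_2,a_3)\mapsto S(a_3)S(a_2)S(a_1)$ is a diffeomorphism from $\{a_2\neq0\}$ onto the
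matrices in $SL_2(\R)$ with non-zero lower right entry, and its inverse is rational. The function $v$ is
not constant and $3\alpha$ is irrational. So there are $c_1>0$ and $i_0$, depending only on $v$ and
$\alpha$, such that for each $x$ the letters of $\ba(x)$ satisfy $|a_{3i-1}(x)|\geq2c_1$ for some
$i\leq i_0$. Let $\beta\geq0$ be a smooth function which vanishes on $[-c_1,c_1]$ and equals $1$
outside $(-2c_1,2c_1)$. The functions
\[ \chi_i=\frac{\beta(a_{3i-1})}{\sum_{i'\leq i_0}\beta(a_{3i'-1})}\quad(i\leq i_0) \]
form a tame partition of unity. Let $T_i=S(a_{3i})S(a_{3i-1})S(a_{3i-2})$ and $Y_i=T_{i-1}\cdots T_1$.
Replace the $i$-th triple of letters by the triple whose matrix is $T_iY_ie^{\chi_iZ}Y_i^{-1}$. On the
support of $\chi_i$ this is a tame change of size at most $Ce^{-Q}$, and elsewhere nothing changes. The
new product is $S(\ba)\prod_ie^{\chi_iZ}=S(\ba)e^Z$.
\end{proof}

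\begin{proof}[Proof of Proposition~\ref{prop:metal}]
Take $w_i$ and $B$ from Lemma~\ref{lem:ell}. Let $\ba_{\varphi,E}(x)$ be the word with letters
$E-v(x+\varphi+i\alpha)-w_i(x)$, and put
\[ A_{\varphi,E}(y)=B(y+\alpha)^{-1}S(\ba_{\varphi,E}(ny))B(y)~. \]
Then $A_{0,E_0}=R_{\rho_0}$. Let $f_{\varphi,E}$ be the lift of the action of $A_{\varphi,E}$ on angles
which depends continuously on the parameters and satisfies $f_{0,E_0}(\vartheta)=\vartheta+\rho_0$. By
tameness and (\ref{eq:twist}), there is $\Theta=e^{CQ}$ such that, for $|\varphi|,|E-E_0|\leq1$,
\[ \|B\|_{C^0},\ \|\partial_\varphi A\|_{C^r},\ \|\partial_EA\|_{C^r},\ |\partial_\varphi f|\leq\Theta~,
   \qquad\partial_Ef\leq-1/\Theta~. \]
Here $r$ is taken from Lemma~\ref{lem:kam}. Let $\delta=\epsilon_0/(2\Theta)$. On the rectangle
\[ |\varphi|\leq\delta/(2\Theta^2)~,\qquad|E-E_0|\leq\delta \]
we have $\|A_{\varphi,E}-R_{\rho_0}\|_{C^r}\leq\epsilon_0$. Let $G$ be the set of points of this
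rectangle at which $\rho(\varphi,E):=\rho(A_{\varphi,E})$ belongs to $\mathcal D$.

If $(\varphi,E)\in G$, then by Lemma~\ref{lem:kam} all iterates of the cocycle $A_{\varphi,E}$ have norm at most
$4$. Write $x=ny$. The transfer matrices of $V$ over any number of complete blocks of length $n$ are then
bounded by $4\Theta^2$, and the two incomplete blocks contribute a factor $e^{Cn}$.

It remains to estimate $|G|$. Fix $\varphi$ with $|\varphi|\leq\delta/(2\Theta^2)$. The bounds on $f$ give
\[ \rho(\varphi,E_0-\delta)\geq\rho_0+\frac\delta{2\Theta}~,\qquad
   \rho(\varphi,E_0+\delta)\leq\rho_0-\frac\delta{2\Theta}~. \]
Since $\rho_0$ is a density point of $\mathcal D$ and $Q$ is large, $\rho(\varphi,\cdot)$ maps the section
$G_\varphi$ onto a set of measure at least $\delta/(2\Theta)$. On the other hand, let $E,E'\in G_\varphi$. The
map which conjugates $A_{\varphi,E}$ to a constant rotation conjugates $A_{\varphi,E'}$ to a cocycle within
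$4\Theta|E-E'|$ of that rotation. Hence $|\rho(\varphi,E)-\rho(\varphi,E')|\leq C\Theta|E-E'|$. It follows
that $|G_\varphi|\geq c\delta/\Theta^2$, and so $|G|\geq e^{-CQ}$.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

Fix $\theta$ and a potential $W$ tending to zero. Let $D_n(E)$ be the characteristic polynomial of the
restriction of $H_\theta+W$ to $\{1,\dots,n\}$, and let $\nu_n$ be the normalized counting measure of its
zeros. The part of $W$ on $[1,\sqrt n)$ has rank at most $\sqrt n$. Hence, by Lemma~\ref{lem:per}(iii),
\[ d(\nu_n,N)\leq\epsilon(n):=Cn^{-c}+\sup_{|m|\geq\sqrt n}|W(m)|~. \]
Proposition~\ref{prop:pot} shows that, for any sequence $n_k$,
\begin{equation}\label{eq:det}
\epsilon(n_k)\log k\to0\quad\Longrightarrow\quad\frac1{n_k}\log|D_{n_k}(E)|\to L(E)\ \text{ for almost every }E~.
\end{equation}

Let $g(m,n;z)$ be the Green function of the restriction of $H_\theta+W$ to $\{1,2,\dots\}$. It is the Borel
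transform of a measure of total variation at most one. So its boundary values exist almost everywhere and
satisfy $|\{E\,\mid\,|g(m,n;E+i0)|>t\}|\leq C/t$. By the Borel--Cantelli lemma, for almost every $E$ we have
$|g(m,n;E+i0)|\leq C_En^3$ for all $m\leq n$. The sequence $\psi(n)=g(1,n;E+i0)$, extended by $\psi(0)=-1$,
is a non-zero solution at energy $E$, and $g(m+1,n;E+i0)=D_m(E)\psi(n)$ for $m<n$. Thus, for almost every $E$,
\begin{equation}\label{eq:weyl}
|D_m(E)|\,|\psi(n)|\leq C_En^3\quad(m<n)~.
\end{equation}
The same considerations apply to the left half-line.

\begin{lemma}\label{lem:noac}
If $W(n)\to0$, then $H^W_{\theta,s}$ has no absolutely continuous spectrum on $\Sigma_0$.
\end{lemma}

\begin{proof}
Choose $n_k$ so sparse that (\ref{eq:det}) applies. By (\ref{eq:weyl}), for almost every $E\in\Sigma_0$ both
$\psi(n_k+1)$ and $\psi(n_k+2)$ tend to zero. The Wronskian of $\psi$ and $\bar\psi$ therefore vanishes, which means that
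$\operatorname{Im}g(1,1;E+i0)=0$. So the right half-line operator has no absolutely continuous spectrum on
$\Sigma_0$, and neither has the left one. Their direct sum differs from $H^W_{\theta,s}$ by an operator of finite rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
In case (a), apply (\ref{eq:det}) to $n_k=\lceil(1+\eta)^k\rceil$, for all rational $\eta>0$. Let $\Phi_n$ be
the transfer matrix over $\{1,\dots,n\}$. It has $D_n$ as an entry, and $\log\|\Phi_n\|$ has bounded
increments. Hence $\liminf\frac1n\log\|\Phi_n(E)\|\geq L(E)$ for almost every $E$. Up to sign, each entry of $\Phi_n$ is a
monic polynomial whose zero counting measure converges weakly to $N$. So
$\limsup\frac1n\log\|\Phi_n(E)\|\leq L(E)$ for every $E$. By Ruelle's theorem \cite{R}, for almost every
$E\in\Sigma_0$ there is a solution with $\frac1n\log|\Psi(n)|\to-L(E)$ as $n\to+\infty$.

In case (b), take $n_1=100$ and $n_{k+1}=\lceil\exp\sqrt{n_k}\,\rceil$. Then $n_{k+2}\geq\exp n_k$, so
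$\log^*\sqrt{n_k}\geq k/2-C$, and (\ref{eq:det}) applies. If $n_k<n\leq n_{k+1}$, then
$n_k\geq\log^2(n-1)$. By (\ref{eq:weyl}) with $m=n_k$, for almost every $E\in\Sigma_0$ and all large $n$,
\[ |\psi(n)|\leq C_En^3\exp\big[-\tfrac12L(E)\log^2(n-1)\big]~. \]

In both cases we have found a null set $X$ such that, for $E\in\Sigma_0\setminus X$, there is a non-zero solution
decaying faster than any power at $+\infty$, and one doing so at $-\infty$. Adding $s\Pi$ does not affect
this property, so $X$ does not depend on $s$. By (\ref{eq:null}), $1_X(H^W_{\theta,s})=0$ for almost every $s$.

Fix such an $s$. By Schnol's theorem (see \cite{CFKS}), there is a polynomially bounded non-zero solution for spectrally
almost every $E$. If $E\in\Sigma_0\setminus X$, its Wronskians with the two decaying solutions vanish. So it is
proportional to both, and $E$ is an eigenvalue. Hence the operator is pure point on $\Sigma_0$. No eigenvalue
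lies in $X$, so in case (a) all the eigenfunctions in question decay at the rate $L(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
If $|\Sigma_\gamma|=0$, then $W_1=W_2=0$ will do, by (\ref{eq:null}). Assume that $|\Sigma_\gamma|>0$. We
construct the potentials at random.

\vspace{2mm}\noindent{\em One block.}
Let $Q=q_m$ and
\[ \Sigma^{(m)}=\{E\in\Sigma\,\mid\,|\Delta_Q(E)|\geq2e^{\gamma Q}\}~. \]
By Lemma~\ref{lem:per}(iii), Proposition~\ref{prop:pot} applies to the measures $\omega_{q_m}$. So almost every
$E\in\Sigma_\gamma$ belongs to $\Sigma^{(m)}$ for all large $m$.

Fix a maximal $1/Q$-separated subset of $\Sigma^{(m)}$. It has at most $CQ$ points. Choose, independently and
uniformly, a point $E_0$ of this subset, a point $x\in\T$, and a number $\sigma\in[-2/Q,2/Q]$. With $n,w_i,G$
associated to $E_0$ by Proposition~\ref{prop:metal}, define the \emph{random sequence of level $m$} by
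\[ Y(ln+i)=w_i(x+ln\alpha)+\sigma\quad(l\in\Z,\ 1\leq i\leq n)~. \]
Then $|Y|\leq C/Q$. Call $Y$ \emph{good} for $(\theta,E)$ if $(\theta-x,E-\sigma)\in G$. In that case all
transfer matrices of $H_\theta+Y$ at energy $E$ are bounded by $e^{CQ}$.

Let $\theta\in\T$ and $E\in\Sigma^{(m)}$. With probability at least $c/Q$ we have $|E_0-E|\leq1/Q$. Given such an $E_0$,
the pair $(\theta-x,E-\sigma)$ is uniformly distributed on $\T\times[E-2/Q,E+2/Q]$, and this set contains $G$.
Therefore, for some $C_4\geq1$,
\begin{equation}\label{eq:good}
\mathbb P\{Y\text{ is good for }(\theta,E)\}\geq e^{-C_4Q}~.
\end{equation}

\vspace{2mm}\noindent{\em The potentials.}
Put $k_m=\lceil e^{2C_4q_m}\rceil$, and say that $k$ has level $m$ if $k_{m-1}<k\leq k_m$. For large $m$ and such
$k$,
\begin{equation}\label{eq:level}
c\log k\leq q_m\leq k~,
\end{equation}
where the second inequality follows from $q_m\leq Cq_{m-1}^\tau$. Let $I_k=(n_k,n_{k+1}]\cap\Z$, where
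\[ n_k=k!\quad\text{for }W_1~,\qquad n_1=2,\ \ n_{k+1}=2^{n_k^2}\quad\text{for }W_2~. \]
Fix a large $m_0$. For each $m>m_0$ and each $k<k_m$ of level $m$, let $W$ coincide on $I_k$ with a copy of the
random sequence of level $m$. On $I_{k_m}$ let $W$ be a constant $\sigma_m$, uniformly distributed in
$[-1/q_m,1/q_m]$. All these choices are independent. At the remaining sites $W=0$.

Clearly $\|W\|_\infty\leq C/q_{m_0}$. By (\ref{eq:level}), $|W|\leq C/\log k$ on $I_k$. For $n\in I_k$ we
have $\log\log n\leq C\log k$ in the first case and $\log^*n\leq2k+C$ in the second. So $W_1$ and $W_2$ decay as
required.

\vspace{2mm}\noindent{\em Proof of (a) and (b).}
There are at least $k_m/2$ independent copies of level $m$. By (\ref{eq:good}), if $E\in\Sigma^{(m)}$, the
probability that none of them is good for $(\theta,E)$ is at most $\exp(-\frac12e^{C_4q_m})$. By the
Borel--Cantelli lemma and the Fubini theorem, the following holds almost surely. For almost every $\theta$ there is a null
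set $X_\theta$ such that, for $E\in\Sigma_\gamma\setminus X_\theta$, the copy used on $I_k$ is good for
$(\theta,E)$ for infinitely many $k$.

Take such $\theta,E,k$, any $s$, and any non-zero solution of $H^W_{\theta,s}\psi=E\psi$. We argue as for sparse
potentials \cite{SS}. Up to the site $n_k$, the vector $\Psi$ can shrink at most exponentially. Within $I_k$
it can shrink by at most the factor $e^{Cq_m}$, and $q_m\leq k\leq n_k$. Therefore
\[ |\Psi(n)|\geq c_\psi e^{-Cn_k}\quad(n\in I_k)~. \]
For $W_1$ we have $n_k/n_{k+1}\to0$, so $\psi$ does not decay exponentially. For $W_2$ we have
$(n_{k+1}-n_k)e^{-2Cn_k}\to\infty$, so $\psi\notin\ell^2$. By (\ref{eq:null}), for almost every $s$ there are
no eigenvalues in $X_\theta$. Now (b) follows from Lemma~\ref{lem:noac}. Part (a) follows from
Theorem~\ref{thm:stable}(b), which applies to $W_1$.

\vspace{2mm}\noindent{\em Proof of (c).}
By the Fubini theorem, it is enough to fix $\theta$, $s$, and an interval $I$ with rational endpoints such that
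$X=I\cap\Sigma_\gamma$ has positive measure, and to show that $1_X(H^W_{\theta,s})\neq0$ almost surely.

Let $E_1\in X$ be a density point of $X$. Let $Q=q_m$ be large, and let $Q'$ be the first denominator which is
at least $Q^2$. Then $Q'\leq CQ^{2\tau}$, so $I_{k_m}$ has more than $4Q'$ sites. By Lemma~\ref{lem:per}(ii), it
supports a non-random unit vector $f$ such that
\[ \|(H^W_{\theta,s}-E_1-\sigma_m)f\|=\|(H_\theta-E_1)f\|\leq C/Q^2~. \]
Let $\mu_f$ be the spectral measure of $f$ for $H^W_{\theta,s}$, and let $I'=[E_1-2/Q,E_1+2/Q]$. By Chebyshev's
inequality, $\mu_f(\R\setminus I')\leq C/Q^2$. Average over $\sigma_m$, using (\ref{eq:avg}) with $\chi$ the
projection onto $\ell^2(I_{k_m})$. This gives
\[ \mathbb E\,\mu_f(\R\setminus X)\leq\frac C{Q^2}+\frac Q2\,|I'\setminus X|~, \]
and the right-hand side tends to zero as $m\to\infty$. If $1_X(H^W_{\theta,s})=0$, then
$\mu_f(\R\setminus X)=1$ for every $m$. So this event has probability zero.
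\end{proof}

\begin{rmk*}
For each given $\theta$, the random potentials have the properties (a)--(c) almost surely, for almost every $s$.
Thus Theorem~\ref{thm:stable} is also sharp at every individual phase.
\end{rmk*}

\section{The almost Mathieu operator}\label{s:amo}

Let $v(x)=2\lambda\cos2\pi x$ with $\lambda>1$. By Herman's bound \cite{H}, $L\geq\log\lambda$, so
$\Sigma_\gamma=\Sigma$ for $\gamma<\log\lambda$. Theorem~\ref{thm:stable} therefore applies to the whole essential
spectrum. In the opposite direction, we have a statement which involves no auxiliary coupling.

\begin{cor}
Let $\lambda>1$, and let $\alpha$ be Diophantine. There are potentials $W_1(n)=O(1/\log\log|n|)$ and
$W_2(n)=O(1/\log\log^*|n|)$ of arbitrarily small supremum norm such that, for almost every $\theta$:
\begin{enumerate}
\item $H_\theta+W_1$ has pure point spectrum, the eigenvalues which lie in $\Sigma$ are dense in $\Sigma$, and none
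of the corresponding eigenfunctions decays exponentially;
\item $H_\theta+W_2$ has no absolutely continuous spectrum and no eigenvalues in $\Sigma$, and its singular continuous
spectrum is $\Sigma$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:sharp} with $\gamma=\frac12\log\lambda$. By the Fubini theorem, there are arbitrarily small $s$ for
which its conclusions hold for almost every $\theta$. Absorb $s\Pi$ into $W_1$ and $W_2$. The perturbations are compact, so
the spectrum outside $\Sigma$ is discrete. Finally, $\Sigma$ is the support of $N$, and $N$ is absolutely continuous by a
theorem of Avila and Damanik \cite{AD}. Hence every open interval which meets $\Sigma$ meets it in a set of
positive measure, and part (c) applies to this interval.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABD} A.~Avila, J.~Bochi, D.~Damanik, Cantor spectrum for Schr\"odinger operators with potentials arising
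from generalized skew-shifts, Duke Math.\ J.\ 146 (2009), 253--280.

\bibitem{AD} A.~Avila, D.~Damanik, Absolute continuity of the integrated density of states for the almost Mathieu
operator with non-critical coupling, Invent.\ Math.\ 172 (2008), 439--453.

\bibitem{AMS} J.~Avron, P.~van Mouche, B.~Simon, On the measure of the spectrum for the almost Mathieu operator,
Comm.\ Math.\ Phys.\ 132 (1990), 103--118.

\bibitem{BG} J.~Bourgain, M.~Goldstein, On nonperturbative localization with quasi-periodic potential,
Ann.\ of Math.\ 152 (2000), 835--879.

\bibitem{BL} J.~Breuer, Y.~Last, Stability of spectral types for Jacobi matrices under decaying random
perturbations, J.\ Funct.\ Anal.\ 245 (2007), 249--283.

\bibitem{CFKS} H.~Cycon, R.~Froese, W.~Kirsch, B.~Simon, Schr\"odinger Operators with Application to Quantum
Mechanics and Global Geometry, Springer, 1987.

\bibitem{DLYZ} D.~Damanik, X.~Li, J.~You, Q.~Zhou, Stability of spectral types of quasi-periodic Schr\"odinger
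operators with respect to perturbations by decaying potentials, arXiv:2212.03113.

\bibitem{DMS} R.~del Rio, N.~Makarov, B.~Simon, Operators with singular continuous spectrum: II. Rank one
operators, Comm.\ Math.\ Phys.\ 165 (1994), 59--67.

\bibitem{DSS} R.~del Rio, B.~Simon, G.~Stolz, Stability of spectral types for Sturm--Liouville operators,
Math.\ Res.\ Lett.\ 1 (1994), 437--450.

\bibitem{DeSS} F.~Delyon, B.~Simon, B.~Souillard, From power pure point to continuous spectrum in disordered
systems, Ann.\ Inst.\ H.~Poincar\'e Phys.\ Th\'eor.\ 42 (1985), 283--309.

\bibitem{DS} E.~Dinaburg, Ya.~Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential,
Funct.\ Anal.\ Appl.\ 9 (1975), 279--289.

\bibitem{GJ} L.~Ge, S.~Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies,
arXiv:2612.25132.

\bibitem{GS} M.~Goldstein, W.~Schlag, Fine properties of the integrated density of states and a quantitative
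separation property of the Dirichlet eigenvalues, Geom.\ Funct.\ Anal.\ 18 (2008), 755--869.

\bibitem{G} A.~Gordon, Pure point spectrum under 1-parameter perturbations and instability of Anderson
localization, Comm.\ Math.\ Phys.\ 164 (1994), 489--505.

\bibitem{H} M.~Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le
caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, Comment.\ Math.\ Helv.\ 58
(1983), 453--502.

\bibitem{J} S.~Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann.\ of Math.\ 150
(1999), 1159--1175.

\bibitem{JS} S.~Jitomirskaya, B.~Simon, Operators with singular continuous spectrum: III. Almost periodic
Schr\"odinger operators, Comm.\ Math.\ Phys.\ 165 (1994), 201--205.

\bibitem{KLS} A.~Kiselev, Y.~Last, B.~Simon, Stability of singular spectral types under decaying perturbations,
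J.\ Funct.\ Anal.\ 198 (2003), 1--27.

\bibitem{R} D.~Ruelle, Ergodic theory of differentiable dynamical systems, Publ.\ Math.\ IH\'ES 50 (1979), 27--58.

\bibitem{Sh} M.~Shamis, Some connections between almost periodic and periodic discrete Schr\"odinger operators
with analytic potentials, J.\ Spectr.\ Theory 1 (2011), 349--362.

\bibitem{Si} B.~Simon, Spectral averaging and the Krein spectral shift, Proc.\ Amer.\ Math.\ Soc.\ 126 (1998),
1409--1413.

\bibitem{SS} B.~Simon, G.~Stolz, Operators with singular continuous spectrum, V. Sparse potentials,
Proc.\ Amer.\ Math.\ Soc.\ 124 (1996), 2073--2080.

\bibitem{SW} B.~Simon, T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for
random Hamiltonians, Comm.\ Pure Appl.\ Math.\ 39 (1986), 75--90.

\end{thebibliography}

\end{document}
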